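\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\dd}{\mathrm{d}}
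\newcommand{\ii}{\mathbf{i}}
\newcommand{\Lie}{\mathcal{L}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ad}{ad}

\title{Unimodularity and Linearization of Poisson Structures\\ with Semisimple Isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the real semisimple Lie algebras $\fg$ for which the modular class is the only obstruction to the smooth linearization of a Poisson structure with isotropy $\fg$. Up to a compact summand, they are $0$, $\fso(2m+1,1)$, $\fsu(n,1)$ and $\fsl_3(\R)$. The case of $\fsu(n,1)$ answers a question of Zeiser. We also obtain a criterion in arbitrary real rank: for a class of algebras containing all the complex semisimple ones, a Poisson structure is linearizable if and only if no leaf near the singular point has larger dimension than the regular coadjoint orbits. The proofs rest on a normalization to infinite order along the normal elements of $\fg$, followed by a gradient flow.
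\end{abstract}

\noindent\emph{Mathematics Subject Classification:} 53D17; 17B20; 58K50.

\section{Introduction}

A Poisson manifold is unimodular if it carries a volume form preserved by all Hamiltonian flows. The obstruction is the modular class \cite{We97}. Near a regular point this class vanishes, so its local behavior is a matter of the singularities. Pedroza, Velasco-Barreras and Vorobiev \cite{PVV} showed that unimodularity around a symplectic leaf forces unimodularity of the transverse Poisson structure, and they described the remaining obstruction under that hypothesis. This leaves the question of what the hypothesis says about the singularity itself.

Let $\Pi$ be a smooth Poisson structure vanishing at a point, with semisimple isotropy algebra $\fg$. Its linear part $\Pi_0$, the Lie--Poisson structure of $\fg$, is unimodular. Hence the modular class of the germ is an obstruction to \emph{linearizability}, that is, to the existence of a local diffeomorphism taking $\Pi$ to $\Pi_0$ \cite{We83}. Linearization is always possible for compact $\fg$, by Conn's theorem \cite{Conn}, and for $\fsl_2(\C)$, by a theorem of M\u{a}rcu\c{t} and Zeiser \cite{MZ2}. It can fail whenever the real rank is at least two \cite{We87}, and also for $\fsl_2(\R)$ and $\fsu(n,1)$ \cite{We83}, \cite[Section 4.3]{DZ}. Zeiser \cite{Ze} proved that for $\fsl_2(\R)$ unimodularity restores linearizability. He asked whether the same holds for all semisimple algebras of real rank one with nonsemisimple compact part \cite[Question 2]{Ze}. These are the sums of $\fsu(n,1)$ with a compact algebra.

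In this paper, we settle the question for every semisimple $\fg$. We prove that \emph{all unimodular germs with isotropy $\fg$ are linearizable if and only if $\fg=\fc\oplus\fg_0$, where $\fc$ is compact semisimple or zero and $\fg_0$ is one of}
\begin{equation}\label{eq:listU}
0,\qquad \fso(2m+1,1)\ \ (m\ge1),\qquad \fsu(n,1)\ \ (n\ge1),\qquad \fsl_3(\R)
\end{equation}
(Theorem \ref{thm:main}). For $\fsu(n,1)$ and $\fsl_3(\R)$ nonlinearizable germs exist, and the theorem identifies them as the germs with nonzero modular class. In particular, Zeiser's question has an affirmative answer. Moreover, $\fsl_3(\R)$ is the only simple algebra of higher real rank for which the modular class decides linearizability.

Unimodularity enters the proof by bounding the dimension of the symplectic leaves, and such a bound suffices for a much larger class of algebras. Suppose that each noncompact simple factor of $\fg$ is
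\begin{equation}\label{eq:listR}
\text{complex},\qquad \fsl_n(\mathbb H),\qquad \fso(2m+1,1),\qquad \fe_{6(-26)},\qquad\text{or}\qquad \fsl_{2m+1}(\R).
\end{equation}
Then \emph{$\Pi$ is linearizable if and only if $\rank\Pi\le\dim\fg-\rank\fg$ near the singular point}. Among the algebras without Hermitian factors, these are exactly the ones for which this criterion is valid (Theorem \ref{thm:rank}). We know of no earlier criterion of this kind in real rank greater than one.

Our approach is based on the cone $Z\subset\fg$ of normal elements. A Poisson structure which agrees with $\Pi_0$ to infinite order along $Z$ is linearizable (Proposition \ref{prop:flow}). This agreement is achieved one stratum of $Z$ at a time, and the obstructions lie in the relative cohomology of the centralizers (Proposition \ref{prop:stratum}). The idea of flowing to the normal elements is due to M\u{a}rcu\c{t} and Zeiser, who used it to compute the Poisson cohomology of the linear structures of $\fsl_2(\R)$ and $\fsl_2(\C)$ \cite{MZ1,MZ2}. We run the flow for the nonlinear structure and combine it with the path method, as used in \cite{CF11}. The Nash--Moser method is then needed only through the Levi decomposition of Monnier and Zung \cite{MoZu}. We also borrow Neeman's gradient inequality \cite{Ne}, the Euler-like sections of \cite{BLM}, and a stability argument for zeros in the spirit of \cite{CF10}. Our counterexamples are volume-preserving versions of Weinstein's deformations \cite{We83,We87}, together with gauge transformations weighted by Casimir functions. The latter are related to the semilocal examples in \cite{DW,Vo}.

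The paper is organized as follows. Section \ref{sec:prelim} introduces adapted charts and the strata of $Z$. In Section \ref{sec:mod} we derive the rank bound from unimodularity. Sections \ref{sec:flow} and \ref{sec:stratum} contain the flow argument and the normalization along a stratum. The counterexamples are constructed in Section \ref{sec:examples}. We prove the two criteria in Section \ref{sec:criteria} and return to symplectic leaves in Section \ref{sec:leaf}.

\section{Preliminaries: Adapted Charts and Normal Elements}\label{sec:prelim}

We refer to \cite{CFM} for Poisson geometry and to \cite{Kn} for the structure and classification of real semisimple algebras. Throughout, $\fg$ is real semisimple of rank $\ell$, and $2R:=\dim\fg-\ell$. Let $B$ be the Killing form, $\theta$ a Cartan involution, $\fg=\fk\oplus\fp$ the Cartan decomposition, and $\langle x,y\rangle=-B(x,\theta y)$. Put $G=\operatorname{Int}(\fg)$. Let $K$ and $L$ be the compact connected subgroups with Lie algebras $\fk$ and $\fl:=[\fk,\fk]$. A noncompact simple algebra is \emph{Hermitian} if $\fk\ne\fl$.

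All objects are smooth, and Poisson structures are considered near $0\in\fg$. A tensor is \emph{flat} along a set if it vanishes there with all its derivatives.

\paragraph{The Poisson Complex.} Identify $\fg^*$ with $\fg$ by means of $B$. An element $X\in\fg$ is then also a constant 1-form, and a $p$-vector field is a function with values in $\wedge^p\fg^*$. In particular,
\[
\Pi_0(x)(X,Y)=B(x,[X,Y]),\qquad \Pi_0^\sharp X=[x,X].
\]
Multivector fields are the cochains of the cotangent Lie algebroid of a Poisson structure $\Pi$. Its differential satisfies $\dd_\Pi Y=-\Lie_Y\Pi$ on vector fields. If $\Pi=\Pi_0+O(|x|^2)$, then
\[
\Pi_t(x):=t^{-1}\Pi(tx),\qquad t\in[0,1],
\]
is a smooth path of Poisson structures from $\Pi_0$ to $\Pi$. Write $\dd_t=\dd_{\Pi_t}$ and $c_t=\partial_t\Pi_t$, so that $\dd_tc_t=0$. If $\phi_t$ is the flow of a time-dependent vector field $Y_t$, then
\begin{equation}\label{eq:moser}
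\partial_t(\phi_t^*\Pi_t)=\phi_t^*(c_t-\dd_tY_t).
\end{equation}
Flatness of $\Pi-\Pi_0$ along a cone, or a bound for the rank of $\Pi$ on a cone, is inherited by the family $\Pi_t$.

\paragraph{Adapted Charts.} We call $\Pi$ \emph{adapted} if $\Pi=\Pi_0+O(|x|^2)$ and $\Pi^\sharp X=\Pi_0^\sharp X$ for all $X\in\fl$. The smooth Levi decomposition \cite[Theorem 1.1]{MoZu}, applied to the compact semisimple subalgebra $\fl$, says that \emph{every Poisson germ with isotropy $\fg$ at a zero is isomorphic to an adapted one}.

An adapted structure is $L$-invariant. It remains adapted under an $L$-equivariant diffeomorphism which is tangent to the identity at $0$ and preserves the functions $B(X,\cdot)$, $X\in\fl$. A cochain is \emph{basic} if it is $L$-invariant and vanishes when one argument lies in $\fl$. If $\Pi$ is adapted, then so is $\Pi_t$, the basic cochains form a subcomplex, and $c_t$ is basic.

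\paragraph{The Strata of Normal Elements.} Consider the cone
\[
Z:=\{x\in\fg\mid[\theta x,x]=0\},
\]
which is the union of the $\theta$-stable Cartan subalgebras. The centralizer $\fm$ of $\xi\in Z$ is reductive and $\theta$-stable. Let $\fz$ be its center, and put
\[
\fs=[\fm,\fm],\qquad \fr=\fm^\perp,\qquad \delta(w)=\det(\ad w|_\fr)\ \ (w\in\fm),\qquad \fz^\circ=\{z\in\fz\mid\delta(z)\ne0\}.
\]
The \emph{stratum} of $\xi$ is $S=K\cdot\fz^\circ$. It consists of the normal elements whose centralizer is $K$-conjugate to $\fm$. There are finitely many strata, since there are finitely many $K$-classes of $\theta$-stable Cartan subalgebras. They are semialgebraic cones, and the points of $\overline S\setminus S=K\cdot(\fz\setminus\fz^\circ)$ have larger centralizers.

Let $H\subset L$ be the stabilizer of $\xi$, with Lie algebra $\fl_\xi=\fl\cap\fm$. The stabilizer of a semisimple element in $\operatorname{Int}(\fg_\C)$ is connected. Hence $K_\xi$, and in particular $H$, acts trivially on $\fz$ and on the invariant polynomials of $\fs$.

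Let $C^p$ be the space of $H$-invariant elements of $\wedge^p\fm^*$ which vanish when one argument lies in $\fl_\xi$. With the Chevalley--Eilenberg differential $\dd$, this complex computes the relative cohomology $\mathrm H^\bullet(\fm,H)$.

We say that $\fg$ is of \emph{type I} if its noncompact simple factors are as in \eqref{eq:listR}. It is of \emph{type II} if $\fg=\fc\oplus\fsu(n,1)$ with $\fc$ compact and $n\ge2$. In type II, we fix a unit vector $\zeta$ in the center of $\fk$.

\begin{lemma}\label{lem:lie}
Let $\fg$ be of type I or II, and let $\xi\in Z$.
\begin{itemize}
\item[(a)] We have $\fk=\fl+(\fk\cap\fm)$. Moreover, $\fl=\fl_\xi\oplus(\fl\cap\fr)$ or $\fs\subset\fl_\xi$.
\item[(b)] The following sequence is exact, the second map being $b\mapsto(\dd b,b|_{\wedge^2\fz})$:
\begin{equation}\label{eq:exact}
C^1\overset{\dd}{\longrightarrow}C^2\longrightarrow C^3\oplus\wedge^2\fz^*.
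\end{equation}
\item[(c)] In type I, $\mathrm H^2(\fm,H)=\wedge^2(\fp\cap\fz)^*$. In type II with $\xi\in\fk$, we have $\mathrm H^2(\fm,H)=0$ and $\dd C^1=\R\,\Pi_0(\zeta)|_{\wedge^2\fm}$. In type I, and in type II with $\xi\notin\fk$, we have $\dd C^1=0$.
\end{itemize}
\end{lemma}

\begin{proof}
In type I we have $\fk=\fl$, so (a) is clear, and $C^\bullet=(\wedge^\bullet(\fp\cap\fm)^*)^H$ has zero differential. The algebra $\fk\cap\fs$ fixes no nonzero vector of $\fp\cap\fs$. So it suffices to show that $\fp\cap\fs$ has no nonzero $H$-invariant 2-form. The 2-forms invariant under $\fk\cap\fs$ are spanned by the K\"ahler forms of the Hermitian factors of $\fs$, and we may treat each simple factor of $\fg$ separately.

The algebras in the first four families of \eqref{eq:listR} have a single conjugacy class of Cartan subalgebras. A Hermitian algebra has both compact and noncompact Cartan subalgebras, so it cannot be a factor of $\fs$ in these cases. For $\fsl_{2m+1}(\R)$, the Hermitian factors of $\fs$ are the algebras $\fsl(E)$, where $E$ is a two-dimensional real eigenspace of the normal matrix $\xi$. There is also a real eigenspace $E'$ of odd dimension. The orthogonal map which is a reflection on $E$, $-1$ on $E'$, and the identity on $(E\oplus E')^\perp$ belongs to $H$. It reverses the K\"ahler form of $\fsl(E)$ and preserves the others. This settles type I.

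Let $\fg$ be of type II. Up to $K$-conjugacy, a $\theta$-stable Cartan subalgebra contains $\zeta$ or $\operatorname{diag}(-2i,0,\dots,0,i,i)$. Neither element lies in $\fl=\fc\oplus\fsu(n)$, which gives the first part of (a).

If $\xi\notin\fk$, then $\fp\cap\fz$ is maximal abelian in $\fp$. Hence $\fs$ is compact and lies in $\fl_\xi$, and the assertions follow. If $\xi\in\fk$, then $\zeta\in\fm$, so $\fk\cap\fr\subset\fl$ and (a) holds. Here $\fm/\fl_\xi=\R\zeta\oplus(\fp\cap\fm)$, and $K_\xi=H\exp(\R\zeta)$ acts on $\fp\cap\fm\cong\C^j$ as $U(j)$. The group $H$ contains a maximal torus of $L$, which fixes no nonzero vector of $\fp=\C^n$ because $n\ge2$. Therefore $C^1=\R B(\zeta,\cdot)$, and $\ii_\zeta b=0$ for all $b\in C^2$. If $\dd b=0$, then $b$ is $\zeta$-invariant by Cartan's formula, hence $U(j)$-invariant. So $b$ is a multiple of the K\"ahler form $\Pi_0(\zeta)|_{\wedge^2\fm}=-\dd B(\zeta,\cdot)$.
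\end{proof}

\paragraph{Extension of Jets.} A \emph{jet} along a set is a field of Taylor series which, locally on that set, comes from a smooth function. We need the following standard form of the Hestenes lemma.

\begin{lemma}\label{lem:whitney}
Let $A'\subset A$ be compact semialgebraic subsets of a Euclidean space. Let $F$ be a jet along $A\setminus A'$, each of whose coefficients tends to zero at $A'$. Then $F$ is the jet of a smooth function which is flat along $A'$.
\end{lemma}

\begin{proof}
Extend $F$ by zero to $A'$. There are $C,\alpha>0$ such that nearby points $x,y\in A$ are joined in $A$ by a subanalytic arc of length at most $C|x-y|^\alpha$ \cite[Section 6]{BM}. Up to finitely many points, the arc consists of finitely many smooth pieces, each lying in $A'$ or in $A\setminus A'$. The coefficients of $F$ are continuous on the arc and obey the chain rule on each piece. Integration along the arc bounds the Taylor remainder of order $k$, for $F$ or any of its derivatives, by a constant times $|x-y|^{\alpha(k+1)}$. Since $k$ is arbitrary, Whitney's extension theorem applies.
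\end{proof}

\section{The Modular Class and the Rank}\label{sec:mod}

For a bivector field $\Pi$ and a volume form $\Omega$, consider the form of mixed degree $\Psi=e^{\ii_\Pi}\Omega$. The Cartan calculus gives
\[
e^{-\ii_\Pi}\dd\Psi=\dd\ii_\Pi\Omega\pm\tfrac12\ii_{[\Pi,\Pi]}\Omega .
\]
Thus \emph{$\Psi$ is closed if and only if $\Pi$ is Poisson and $\Omega$ is invariant under its Hamiltonian flows}. Note also that $\alpha\wedge\Psi=0$ for every covector $\alpha$ with $\Pi^\sharp\alpha=0$.

\begin{proposition}\label{prop:rank}
Suppose that $\rank\fl=\ell-1$, and let $\fh$ be a $\theta$-stable Cartan subalgebra with $\dim(\fh\cap\fl)=\ell-2$. If $\Pi$ is adapted and unimodular, then $\rank\Pi\le2R$ on $\fh$ near $0$.
\end{proposition}

\begin{proof}
Let $\Omega$ be an invariant volume form on a ball. The form $\beta=\ii_{\Pi^{R+1}}\Omega$ is closed and has degree $\ell-2$. Choose a basis $X_1,\dots,X_{\ell-2}$ of $\fh\cap\fl$, and put $x_i=B(X_i,\cdot)$. At $x\in\fh$ we have $\Pi^\sharp\dd x_i=[x,X_i]=0$, hence $\dd x_i\wedge\beta=0$. It follows that
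\[
\beta=f\,\dd x_1\wedge\dots\wedge\dd x_{\ell-2}\qquad\text{at the points of }\fh,
\]
for a function $f$ on $\fh$. The pull-back of $\beta$ to $\fh$ is closed, so $f$ factors through the orthogonal projection onto $\fh\cap\fl$.

A point $x\in\fl$ commutes with a Cartan subalgebra of $\fl$, and this subalgebra lies in the kernel of $\Pi(x)$. Hence $\rank\Pi(x)\le2R+1$. The rank is even, so $\beta(x)=0$. Therefore $f=0$.
\end{proof}

\section{Flat Perturbations along the Normal Elements}\label{sec:flow}

In this section $\fg$ is any semisimple algebra. Define $\mu(x)=[\theta x,x]\in\fp$. For $Y\in\fp$ the operator $\ad Y$ is symmetric, and
\begin{equation}\label{eq:mu}
\langle\mu(x),Y\rangle=\langle[Y,x],x\rangle,\qquad\langle D\mu_x(v),Y\rangle=2\langle[Y,x],v\rangle.
\end{equation}
So the gradient of $|\mu|^2/4$ is $[\mu,x]$. We recall Neeman's inequality \cite{Ne} with a proof.

\begin{lemma}\label{lem:neeman}
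There is $c>0$ such that $|[\mu(x),x]|^2\ge c|\mu(x)|^3$ for all $x\in\fg$.
\end{lemma}

\begin{proof}
By $K$-invariance, we may assume that $\mu=|\mu|\nu$, where $\nu$ is a unit vector in a fixed maximal abelian subspace $\fa\subset\fp$. Let $x=\sum x_\lambda$ be the weight decomposition for $\fa$. Fix a unit vector $\nu_0\in\fa$. For $\nu$ near $\nu_0$ we have $\lambda(\nu_0)\le C\lambda(\nu)^2$ for all weights $\lambda$. By \eqref{eq:mu},
\[
\tfrac12|\mu|^3\le|\mu|^2\langle\mu,\nu_0\rangle=|\mu|^2\sum\lambda(\nu_0)|x_\lambda|^2\le C\sum\lambda(\mu)^2|x_\lambda|^2=C|[\mu,x]|^2.
\]
The unit sphere of $\fa$ is compact, so the lemma follows.
\end{proof}

\begin{proposition}\label{prop:flow}
If $\Pi$ is Poisson and $\Pi-\Pi_0$ is flat along $Z$, then $\Pi$ is linearizable.
\end{proposition}

\begin{proof}
By the \L ojasiewicz inequality, every derivative of $\Pi_t-\Pi_0$ with respect to $(t,x)$ is $O(|\mu|^N)$ for all $N$. Regard $\mu$ as a 1-form, and let $\varphi_\tau$ be the flow, for fixed $t$, of
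\[
V=\Pi_t^\sharp\mu=-[\mu,x]+O(|\mu|^\infty).
\]
On a small ball, \eqref{eq:mu} and Lemma \ref{lem:neeman} give
\[
V|x|^2=-2|\mu|^2+O(|\mu|^3)\le0,\qquad V|\mu|^2=-4|[\mu,x]|^2+O(|\mu|^4)\le-c|\mu|^3 .
\]
So the flow stays in the ball for all $\tau\ge0$, and uniformly in $(t,x)$,
\begin{equation}\label{eq:decay}
|\mu(\varphi_\tau x)|\le C(1+\tau)^{-1}.
\end{equation}

The section $\mu$ generates a flow of automorphisms of the cotangent algebroid of $\Pi_t$. Its action on cochains commutes with $\dd_t$, has generator $\dd_t\ii_\mu+\ii_\mu\dd_t$, and is given by
\[
(T_\tau a)(x)=a(\varphi_\tau x)(U_\tau\,\cdot\,,\dots,U_\tau\,\cdot\,),\qquad\partial_\tau U_\tau=M(\varphi_\tau x)U_\tau,\quad U_0=\operatorname{Id}_\fg .
\]
Here $MY$ is minus the algebroid bracket of $\mu$ with the constant section $Y$. By the Leibniz rule,
\[
MY=D\mu_x([x,Y])+O(|\mu||Y|).
\]
We claim that
\begin{equation}\label{eq:onesided}
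\langle DV\,v,v\rangle\le C|\mu||v|^2,\qquad\langle MY,Y\rangle\le C|\mu||Y|^2 .
\end{equation}
The first inequality holds because the Hessian of $|\mu|^2/2$ is $(D\mu)^{T}D\mu+O(|\mu|)$. For the second, consider the operator $Y\mapsto D\mu_x([x,Y])$, which takes values in $\fp$. On $\fk$ it equals $[\mu,\cdot]$, by equivariance. On $\fp$ its quadratic form is $-2|[Y,x]|^2\le0$, by \eqref{eq:mu}. This proves \eqref{eq:onesided}.

By \eqref{eq:decay} and \eqref{eq:onesided}, the propagators of $DV$ and $M$ along a trajectory, between any times $0\le\tau'\le\tau$, have norm at most $(1+\tau)^C$. Each $(t,x)$-derivative of $\varphi_\tau$ solves a linear equation with matrix $DV$, whose source is a polynomial in lower derivatives with bounded coefficients. By induction and variation of constants, it grows at most polynomially in $\tau$. The same argument then applies to $U_\tau$, with matrix $M$.

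On the other hand, every derivative of $c_t$, evaluated at $\varphi_\tau x$, is $O(\tau^{-N})$ for all $N$. Hence $T_\tau c_t$ and $T_\tau\ii_\mu c_t$ decay faster than any power of $\tau$, with all their $(t,x)$-derivatives. Therefore
\[
Y_t:=-\int_0^\infty T_\tau\ii_\mu c_t\,\dd\tau
\]
is smooth in $(t,x)$ and vanishes at $x=0$. Moreover, $\dd_tY_t=-\int_0^\infty\partial_\tau T_\tau c_t\,\dd\tau=c_t$. By \eqref{eq:moser}, the time-one flow of $Y_t$ linearizes $\Pi$.
\end{proof}

\section{Normalization along a Stratum}\label{sec:stratum}

Let $\fg$ be of type I or II. Fix a stratum $S$, with the notation of Section \ref{sec:prelim}. For an adapted Poisson structure $\Pi$, consider the condition
\begin{equation}\label{eq:R}
\mathrm H^2(\fm,H)=0\qquad\text{or}\qquad\rank\Pi\le2R\ \text{ on $\fm$ near }0.
\end{equation}

\begin{proposition}\label{prop:stratum}
Let $Z'$ be a closed union of strata which contains $\overline S\setminus S$ and is disjoint from $S$. Suppose that $\Pi$ is adapted and satisfies \eqref{eq:R}, and that $\Pi-\Pi_0$ is flat along $Z'$. Then $\Pi$ is isomorphic to an adapted structure $\Pi'$ such that $\Pi'-\Pi_0$ is flat along $Z'\cup S$.
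\end{proposition}

The proof occupies the rest of this section.

\paragraph{Coordinates and Growth Conditions.} Put $\fq=\fp\cap\fr$, and write $w=z+y\in\fz\oplus\fs=\fm$. Consider the map
\begin{equation}\label{eq:chart}
L\times_H(\fq\times\fm)\to\fg,\qquad(g,u,w)\mapsto g\cdot(w+[u,w]).
\end{equation}
By Lemma \ref{lem:lie}(a), we have $S=L\cdot\fz^\circ$ and $\fg/\fm\cong\fl/\fl_\xi\oplus\fq$. So the Jacobian of \eqref{eq:chart} at $(1,0,z)$ is a nonzero constant times $\delta(z)$. The map $L\times_H\fz^\circ\to\fg\setminus Z'$ is a proper immersion, whose fibers are the orbits of the finite group $N_L(\fm)/H$. Thus $S$ is a submanifold, and \eqref{eq:chart} gives coordinates along a finite cover of $S$, with normal variables $(u,y)$.

Consider functions of $(t,z)\in[0,1]\times\fz^\circ$, with $z$ near $0$. We call such a function \emph{moderate} if each of its derivatives is $O(|\delta(z)|^{-N})$ for some $N$. We call it \emph{rapid} if each derivative is $O(|\delta(z)|^{N})$ for all $N$. An $L$-invariant jet along $S$ is moderate or rapid if all its Taylor coefficients are so. By the formula for the Jacobian, these notions are the same in the coordinates \eqref{eq:chart} and in linear coordinates on $\fg$.

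On $\fz$, the polynomial $\delta$ is a product of complex linear forms. Hence, if $S\ne\{0\}$,
\[
\operatorname{dist}(z,Z')\le\operatorname{dist}(z,\fz\setminus\fz^\circ)\le C|\delta(z)|^{1/\dim\fr}.
\]
So an invariant tensor which is flat along $Z'$ has a rapid jet along $S$. Conversely, by Lemma \ref{lem:whitney} and averaging, a rapid invariant jet comes from a smooth invariant tensor which is flat along $Z'$ and depends smoothly on $t$.

If $S\ne\{0\}$, then $\delta(0)=0$, so a rapid function can be made uniformly small by shrinking the neighborhood of $0$. We shall do this only finitely many times. If $S=\{0\}$, then $Z'$ is empty, the growth conditions are void, and the quantities required to be small below are zero.

\paragraph{The Transverse Structure.} At $w\in\fm$, the form $\Pi_0(w)$ is block diagonal for $\fg=\fm\oplus\fr$, and the determinant of its $\fr$-block is a constant times $\delta(w)$. On the balls $|w-z|\le\delta(z)^2$, all derivatives of $\Pi-\Pi_0$ are $O(|\delta(z)|^N)$ for all $N$. So on these balls $\fm$ is a Poisson transversal for $\Pi$, with induced structure
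\[
P=\Pi_{\fm\fm}-\Pi_{\fm\fr}\Pi_{\fr\fr}^{-1}\Pi_{\fr\fm},\qquad\rank\Pi=\dim\fr+\rank P .
\]
The difference between $P$ and the linear structure $P_0$ of $\fm$ satisfies the same estimates. Moreover, $P$ is $H$-invariant, and $P^\sharp X=P_0^\sharp X$ for $X\in\fl_\xi$. On $\fm$, the word \emph{basic} will refer to $H$ and $\fl_\xi$. The second alternative in \eqref{eq:R} gives
\begin{equation}\label{eq:Prank}
P^{r+1}=0,\qquad\text{where }2r=\dim\fs-\rank\fs .
\end{equation}
The same statements hold for the structures $P_t$ induced by $\Pi_t$.

\begin{lemma}\label{lem:zeros}
After a change of coordinates which preserves the hypotheses of Proposition \ref{prop:stratum}, the structure $P$ vanishes on $\fz^\circ$.
\end{lemma}

\begin{proof}
We may assume that $S\ne\{0\}$. For $z\in\fz^\circ$ we first choose a nearby $H$-fixed point $z'$. If $\dd C^1=0$, put $z'=z$. Otherwise, Lemma \ref{lem:lie}(c) gives $\zeta\in\fm$, $\mathrm H^2(\fm,H)=0$ and $\dd C^1=\R P_0(\zeta)$. Since $P_0(z+\kappa\zeta)=\kappa P_0(\zeta)$, the implicit function theorem shows that the equation
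\[
\langle P(z+\kappa\zeta),P_0(\zeta)\rangle=0,\qquad|\kappa|\le\delta(z)^2,
\]
has a unique solution $\kappa(z)$, and that this solution is rapid. In this case put $z'=z+\kappa(z)\zeta$.

In both cases, $b:=P(z')$ belongs to $C^2$, is rapid, and is orthogonal to $\dd C^1$. We claim that $b=0$. Let $\epsilon$ be the $C^1$-norm of $P-P_0$ on the ball around $z$. The Jacobi identity for $P$ at $z'$ gives $|\dd b|\le C\epsilon|b|$. If $\mathrm H^2(\fm,H)=0$, then $|b|\le C|\dd b|$, and the claim follows because $\epsilon$ is small.

Otherwise, $z'=z$ and \eqref{eq:Prank} holds. Suppose that $b\ne0$, and fix a regular element $y\in\fs$. For $s\in[0,1]$,
\[
|b|^{-1}P(z+s|b|y)=b/|b|+sP_0(y)+O(\epsilon).
\]
So the polynomial $(b/|b|+sP_0(y))^{r+1}$ in $s$ is $O(\epsilon)$ on $[0,1]$. Its coefficient of $s^r$ is then also $O(\epsilon)$, that is, $|P_0(y)^r\wedge b|\le C\epsilon|b|$. Since $P_0(y)$ has rank $2r$ and annihilates $\fz$, the restriction of $b$ to $\wedge^2\fz$ is $O(\epsilon|b|)$. The exactness of \eqref{eq:exact} now gives $|b|\le C\epsilon|b|$, a contradiction. This proves the claim.

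It remains to move $z'$ to $z$ when $\dd C^1\ne0$. By uniqueness, $\kappa$ is invariant under $N_L(\fm)$. Taken independent of $(g,u,y)$, it defines a rapid invariant jet along $S$. Extend this jet to an $L$-invariant function $\tilde\kappa$ which is flat along $Z'$. The diffeomorphism $x\mapsto x+\tilde\kappa(x)\zeta$ preserves $\fm$, adaptedness, and the flatness along $Z'$. Condition \eqref{eq:R} persists because $\mathrm H^2(\fm,H)=0$. We replace $\Pi$ by its pull-back.
\end{proof}

From now on $P$ vanishes on the cone $\fz^\circ$, and hence so does every $P_t$.

\begin{lemma}\label{lem:formal}
There is a basic vector field $W_t$ on $\fm$, given by a formal series in $y$ with rapid coefficients and without constant term, such that $\dd_{P_t}W_t=\partial_tP_t$. If $\fs\subset\fl_\xi$, we may take $W_t=0$. If $S=\{0\}$, we may take $W_t=O(|y|^2)$.
\end{lemma}

\begin{proof}
Let $\fm_{t,z}$ be the isotropy algebra of $P_t$ at $z$. It is the space $\fm$ with a bracket which differs from the original one by a rapid term. The group $H$ acts on it by automorphisms, and the brackets with elements of $\fl_\xi$ are unchanged. Since $P_t$ vanishes on $\fz^\circ$, all brackets lie in the conormal space $\fs$. With the new bracket, $\fs$ is still semisimple. Hence $\fm_{t,z}=\fs\oplus\fz_{t,z}$, where the center $\fz_{t,z}$ is close to $\fz$.

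We construct $W_t$ degree by degree, starting from $0$. Suppose that $W$ is a partial sum for which
\[
e=\partial_tP_t-\dd_{P_t}W=(\partial_t+\Lie_W)P_t
\]
has no terms of degree less than $j$ in $y$, where $j\ge1$. For each $(t,z)$, its term $e_j$ of degree $j$ is a basic 2-cocycle of $\fm_{t,z}$ with values in $S^j\fs$. Indeed, derivatives with respect to $z$ contribute only in higher degree, because $P_t=O(|y|)$. It suffices to find a basic primitive of $e_j$ with rapid coefficients.

Let $X_a,X^a$ be dual bases of $\fs$ for its new Killing form. Put $\Gamma=\sum X^aX_a$, acting on $S^j\fs$, and $h=\sum X^a\ii_{X_a}$. Then $h$ preserves basic cochains, and $\dd h+h\dd=\Gamma$. The Casimir operator $\Gamma$ is diagonalizable, and its kernel is the space of invariants. By the rigidity of semisimple algebras, its spectrum does not depend on $(t,z)$. So the projection onto $\ker\Gamma$ and the inverse of $\Gamma$ on its image are fixed polynomials in $\Gamma$. Write $e_j=e'+e''$, with values in the kernel and the image of $\Gamma$, respectively. Then $h\Gamma^{-1}e''$ is a rapid basic primitive of $e''$.

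The compact group $H$ acts trivially on $\ker\Gamma$ for $t=0$, and so for all $t$ by continuity. Thus $e'\in C^2\otimes\ker\Gamma$. Suppose that \eqref{eq:Prank} holds. Then
\[
(r+1)P_t^r\wedge e=(\partial_t+\Lie_W)P_t^{r+1}=0.
\]
The linear part of $P_t$ at $z$ annihilates $\fz_{t,z}$ and has generic rank $2r$. So the term of degree $r+j$ in this identity shows that $e_j$, and hence $e'$, vanishes on $\wedge^2\fz_{t,z}$.

The analog of \eqref{eq:exact} for $\fm_{t,z}$ is a complex, and it is a small perturbation of an exact sequence. Denote its maps by $\dd$ and $D$, and put $\Delta=\dd\dd^*+D^*D$. Then $\Delta$ is invertible, under a smallness condition which does not depend on $j$. Since $De'=0$, the cochain $\dd^*\Delta^{-1}e'$ is a rapid basic primitive of $e'$. If instead $\mathrm H^2(\fm,H)=0$, the same argument applies with the summand $\wedge^2\fz^*$ omitted from \eqref{eq:exact}. This completes the induction.

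If $\fs\subset\fl_\xi$, the differential vanishes on basic cochains with values in $S^j\fs$. Then each $e_j$, being exact, is zero. If $S=\{0\}$, the induction starts at $j=2$.
\end{proof}

\paragraph{Extension off the Transversal.} The next step is a formal version of the method of \cite{BLM}.

\begin{lemma}\label{lem:extend}
There is a rapid jet $Y_t$ along $S$ of a basic vector field, vanishing on $S$, such that $\dd_tY_t=c_t$ as jets along $S$.
\end{lemma}

\begin{proof}
We work with formal series in $(u,y)$ in the coordinates \eqref{eq:chart}. Define $Y'(g,u,w)=g\cdot W_t(w)\in\fg$. By Lemmas \ref{lem:lie}(a) and \ref{lem:formal}, the vector $W_t(w)\in\fm$ is orthogonal to $\fl$. So $Y'$ is basic, and $c'=c_t-\dd_tY'$ is a rapid basic cocycle.

The covectors $\alpha$ along $\fm$ with $\Pi_t^\sharp\alpha\in\fm$ form a subalgebroid $A_\fm$, isomorphic to the cotangent algebroid of $P_t$. Restriction to $A_\fm$ is a cochain map which sends $c_t$ to $\partial_tP_t$ and $Y'$ to $W_t$. Hence $c'$ vanishes on $A_\fm$. Let $Q=\{u=0\}$ and $A_Q=(\Pi_t^\sharp)^{-1}(TQ)$. Along $\fm$ we have $A_Q=A_\fm+\fl$. Since $c'$ is basic, it vanishes on $A_Q$.

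For $X\in\fq$, let $\Lambda_wX\in\fq$ be the $u$-component of $\Pi_t^\sharp X$ at $w\in\fm$. For $\Pi_0$ this map is $-\operatorname{Id}$, and in general it differs from $-\operatorname{Id}$ by a rapid term. So it has a moderate inverse. In particular, the cochains $\dd_tu_a$ are independent along $Q$, where the $u_a$ are local components of $u$. The ideal $J$ of cochains vanishing on $A_Q$ is therefore locally generated by the $u_a$ and the $\dd_tu_a$.

Consider the invariant section $\eta(g,u,w)=g\cdot\Lambda_w^{-1}u$ and the derivation
\[
E=\dd_t\ii_\eta+\ii_\eta\dd_t.
\]
It commutes with $\dd_t$ and preserves basic cochains. Since $\eta$ vanishes on $Q$, the image of $E$ lies in $J$. Moreover, $Eu_a=u_a+O(|u|^2)$, and so $E\dd_tu_a\equiv\dd_tu_a$ modulo $J^2$. Hence $E$ acts on $J^j/J^{j+1}$ as multiplication by $j$, and it is invertible on $J$. Explicitly,
\[
E^{-1}c'=\sum_{j\ge1}a_j/j,\qquad a_1=c',\quad a_{j+1}=a_j-Ea_j/j\in J^{j+1}.
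\]
Only finitely many terms contribute to each Taylor coefficient, and $E$ has moderate coefficients. So $E^{-1}c'$ is a rapid basic cocycle, and $c'=\dd_t\ii_\eta E^{-1}c'$.

The jet $Y'+\ii_\eta E^{-1}c'$ has the required properties along the finite cover of $S$. Its average over $N_L(\fm)/H$ descends to $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stratum}]
Extend the jet of Lemma \ref{lem:extend}, as a map with values in $\fl^\perp$, to a smooth basic vector field $Y_t$ which is flat along $Z'$. Its flow $\phi_t$ fixes $Z'\cup S$ pointwise, is tangent to the identity at $0$, and preserves adaptedness. The bivector $c_t-\dd_tY_t$ is flat along $Z'\cup S$. By \eqref{eq:moser}, so is $\phi_1^*\Pi-\Pi_0$.
\end{proof}

\begin{corollary}\label{cor:lin}
Let $\fg$ be of type I or II, and let $\Pi$ be a Poisson germ with isotropy $\fg$. Suppose that every adapted structure isomorphic to $\Pi$ satisfies \eqref{eq:R} for every stratum. Then $\Pi$ is linearizable.
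\end{corollary}

\begin{proof}
Choose an adapted chart, and apply Proposition \ref{prop:stratum} to the strata in order of decreasing $\dim\fm$. Then apply Proposition \ref{prop:flow}.
\end{proof}

\section{Gauge Transformations and Unimodular Deformations}\label{sec:examples}

We now construct unimodular structures which are not linearizable. A form of mixed degree is \emph{pure} if at each point it equals $e^\omega\wedge\vartheta$, where $\omega$ is a 2-form and $\vartheta\ne0$ is decomposable. If its top component $\Omega$ does not vanish, then it equals $e^{\ii_\Pi}\Omega$ for a unique bivector $\Pi$, and the image of $\Pi^\sharp$ is the kernel of $\vartheta$. Multiplication by the exponential of a 2-form acts on $\Pi$ as a pointwise gauge transformation; see \cite{ABM}. By Section \ref{sec:mod}, a closed pure form with nonvanishing top component defines a unimodular Poisson structure. Put $\Psi^0=e^{\ii_{\Pi_0}}\Omega_0$, where $\Omega_0$ is a constant volume form on $\fg$.

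\paragraph{Passing to Germs.} Call a closed set $F\subset\fg$ a \emph{shell} if some continuous function on $\fg$, positively homogeneous of degree one, lies between two positive constants on $F$. The functions we use are the largest modulus and the largest imaginary part of an eigenvalue of $\ad x$.

Let $\Psi^s$ be a smooth family of closed pure forms on $\fg$ which deforms $\Psi^0$ and equals $\Psi^0$ outside a shell $F$. On any given ball, for small $s$, it defines a Poisson structure $\Pi^s$ with an invariant volume form $v^s\Omega_0$. Choose $\lambda_k\to0$ so fast that the ranges of the homogeneous function on the sets $\lambda_kF$ have disjoint closures. Then choose $s_k\ne0$ so small that
\begin{equation}\label{eq:glue}
\Pi=\Pi_0+\sum_k\lambda_k(\Pi^{s_k}-\Pi_0)(x/\lambda_k),\qquad v=1+\sum_k(v^{s_k}-1)(x/\lambda_k)
\end{equation}
converge in $C^\infty$ on the unit ball. The summands have disjoint supports and vanish near $0$. So $\Pi$ is Poisson, $\Pi-\Pi_0$ is flat at $0$, and $v\Omega_0$ is an invariant volume form near $0$. Given a compact subset of $F$, every neighborhood of $0$ contains, for large $k$, a rescaled copy of $\Pi^{s_k}$ near that subset.

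\begin{proposition}\label{prop:gauge}
Suppose that $\fg$ has a noncompact simple factor which is neither Hermitian nor listed in \eqref{eq:listR}. Then there is a unimodular, nonlinearizable Poisson germ with isotropy $\fg$ and rank at most $2R$.
\end{proposition}

\begin{proof}
Let $\fg_1=\fk_1\oplus\fp_1$ be that factor, and let $\ft_1$ be a Cartan subalgebra of the semisimple algebra $\fk_1$. There is a nonzero weight $\lambda$ of $\ft_1$ on $\fp_1$ which is not proportional to a root of $\fk_1$. Indeed, if $\rank\fk_1=\rank\fg_1$, any noncompact root will do. The remaining algebras are
\[
\fsl_{2m}(\R)\ \ (m\ge2),\qquad\fso(2p+1,2q+1)\ \ (p,q\ge1),\qquad\fe_{6(6)}.
\]
Their compact parts have types $D_m$, $B_p\times B_q$ and $C_4$. In the usual coordinates, we take $\lambda=2e_1$, $e_1+e_1'$ and $e_1+e_2+e_3+e_4$, respectively.

Choose $\xi\in\ker\lambda$ on which no root of $\fk_1$ vanishes. Then $K_\xi$ is connected and acts trivially on $\ft_1$. Take a nonzero $Y\in\fp_1$ in the real weight space of $\pm\lambda$, and $T\in\ft_1$ with $\lambda(T)\ne0$. The element $X=[Y,[T,Y]]$ lies in $\fk_1\cap\fs\subset\ft_1$. It is nonzero, since $B(X,T)=|[T,Y]|^2$. Thus $B(X,[\cdot,\cdot])$ defines a closed invariant 2-form on $K/K_\xi$.

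By Harish-Chandra's descent \cite[Part I, Sections 1--2]{Va}, an invariant open neighborhood $U$ of $G\cdot\xi$ fibers equivariantly over $G/G_\xi$. Moreover, there is a $G$-invariant smooth function $f$ on $\fg$ which equals $1$ near $\xi$ and whose support is a shell contained in $U$. The space $G/G_\xi$ retracts $K$-equivariantly onto $K/K_\xi$ \cite{Mo}. Let $\beta$ be the pull-back to $U$ of the above 2-form, and put
\[
\Psi^s=e^{sf\beta}\wedge\Psi^0 .
\]
This form is pure. It is closed because $f$ is a Casimir function, so that $\dd f\wedge\Psi^0=0$. The structures $\Pi^s$ and the sum \eqref{eq:glue} have the same rank as $\Pi_0$ at every point.

The cocycle $\Pi_0$ is exact, with the Euler field as a primitive. So every linearizable structure is exact near $0$, and it suffices to show that $\Pi^s$ is not exact near $K\cdot\xi$ for $s\ne0$. Near this orbit $f=1$, so the gauge transformation identifies the cotangent algebroids of $\Pi^s$ and $\Pi_0$ \cite{SW}. It takes the cocycle $\Pi^s$ to $\Pi_0\pm s\tilde\beta$, where $\tilde\beta=\beta(\Pi_0^\sharp\cdot,\Pi_0^\sharp\cdot)$.

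Suppose that $\tilde\beta=\dd_{\Pi_0}a$ near $K\cdot\xi$. By averaging, we may take $a$ to be $K$-invariant. Evaluate the equation at $\xi$. On pairs of elements of $\fm$ the anchor vanishes, and we find that $a(\xi)$ annihilates $\fs$. On pairs $Y_1,Y_2\in\fk$, invariance gives
\[
a(\xi)([Y_1,Y_2])=B(X,[Y_1,Y_2]).
\]
Since $X\in\fs\cap[\fk,\fk]$, we obtain $B(X,X)=a(\xi)(X)=0$. This is impossible, because $B$ is definite on $\fk$.
\end{proof}

Let $d(\fg)$ be the sum of the real rank of $\fg$ and the dimension of the center of $\fk$.

\begin{proposition}\label{prop:deform}
Suppose that $d(\fg)\ge3$, or that $\fg$ has real rank two and a single conjugacy class of Cartan subalgebras. Then there is a unimodular, nonlinearizable Poisson germ with isotropy $\fg$.
\end{proposition}

\begin{proof}
Let $\fh=\ft\oplus\fa$ be a $\theta$-stable Cartan subalgebra with $\fa$ maximal abelian in $\fp$, and let $G_\fh$ be its centralizer. Let $O$ be an open set of regular elements of $\fh$ whose translates under the Weyl group $N_G(\fh)/G_\fh$ are disjoint. The adjoint action identifies $G/G_\fh\times O$ with an open subset of $\fg$. If a subset of $O$ is closed in $\fh$, then its $G$-saturation is closed in $\fg$.

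Each $X\in\fh$ defines a closed invariant 2-form $\omega_X=\pm B(X,[\cdot,\cdot])$ on $G/G_\fh$. For the appropriate sign,
\[
\Psi^0=e^{\omega_x}\wedge\varsigma\qquad\text{on }G/G_\fh\times O,
\]
where $x\in O$ and $\varsigma$ is a volume form on $O$.

The space $G/G_\fh$ retracts by deformation onto $K/(K\cap G_\fh)$ \cite{Mo}. On the latter, $\omega_X$ vanishes for $X\in\fa$. Let $\zeta$ be central in $\fk$, with orthogonal projection $\zeta_\ft\in\ft$. Then $B(\zeta-\zeta_\ft,\cdot)$ defines an invariant 1-form on $K/(K\cap G_\fh)$ with differential $\pm\omega_{\zeta_\ft}$. Hence $\omega_X$ is exact for all $X$ in the span $\fe$ of $\fa$ and these elements $\zeta_\ft$. If $\zeta_\ft=0$ for some $\zeta\ne0$, the same 1-form is closed and nowhere zero. It then pulls back to a closed, nonexact 1-form $\gamma$ on $G/G_\fh$.

Choose a basis $X_1,\dots,X_\ell$ of $\fh$ whose first $k$ vectors form a basis of $\fe$. Let $x_i$ be the corresponding coordinates, and choose primitives $\omega_{X_i}=\dd\alpha_i$ for $i\le k$. Put
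\[
\omega=\sum_{i\le k}\dd(x_i\alpha_i)+\sum_{i>k}x_i\omega_{X_i}.
\]
Then $\Psi^0=e^\omega\wedge\varsigma$, and $\dd\omega$ lies in the ideal generated by the $\dd x_i$ with $i>k$. So the form
\[
\Psi^s=e^\omega\wedge(\varsigma+s\sigma)
\]
is closed whenever $\dd\sigma=0$ and $\dd x_i\wedge\sigma=0$ for $i>k$. In each of the following cases, $\varsigma+s\sigma$ is pure and $\sigma$ is supported in a shell. We extend $\Psi^s$ by $\Psi^0$ to all of $\fg$.

\emph{Case 1: $k\ge3$.} Take $\sigma=\dd f\wedge\dd x_4\wedge\dots\wedge\dd x_\ell$, with $0\ne f\in C_c^\infty(O)$. Where $\sigma\ne0$, the rank of $\Pi^s$ is $2R+2$. So \eqref{eq:glue} is not linearizable.

\emph{Case 2: $k\ge2$ and $\gamma$ exists.} Take $\sigma=\gamma\wedge\dd f\wedge\dd x_3\wedge\dots\wedge\dd x_\ell$, with $f\in C_c^\infty(O)$. We can write $\sigma=\gamma\wedge\ii_V\varsigma$ for a vector field $V$ on $O$. The form $\varsigma+s\sigma$ is decomposable, and the leaves of $\Pi^s$ are defined by $\dd x+s\gamma V=0$. Choose $f$ so that $V(x_0)=0$ and $DV(x_0)\ne0$ at some point $x_0$. For small $s\ne0$, the leaves have dimension $2R$, and some loop in $K\cdot x_0$ has nontrivial holonomy. In contrast, the leaves of $\Pi_0$ of dimension $2R$ have no holonomy, since the basic invariant polynomials have independent differentials along them \cite{Ko}. So \eqref{eq:glue} is not linearizable.

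\emph{Case 3: the real rank is two and all Cartan subalgebras are conjugate.} Then $\fe=\fa$, and we take $X_3,\dots,X_\ell\in\ft$. There are no real roots, so $\ft$ contains a regular element. Let $O'$ be a small ball around it in $\ft$. The roots are imaginary on $\ft$ and real on $\fa$, and the Weyl group preserves both subspaces. So we may take $O=O'+\fa$. Put $\sigma=f\,\dd x_3\wedge\dots\wedge\dd x_\ell$, with $0\ne f\in C_c^\infty(O')$. The rank jumps as in Case 1.

Finally, suppose that $d(\fg)\ge3$. The dimension of the center of $\fk$ is at most the real rank, so $k\ge\dim\fa\ge2$. If $\zeta\mapsto\zeta_\ft$ is injective, then $k=d(\fg)$ and Case 1 applies. Otherwise Case 2 applies.
\end{proof}

\section{Linearization Criteria}\label{sec:criteria}

We first state the criterion in terms of the rank.

\begin{theorem}\label{thm:rank}
Let $\fg$ be a semisimple algebra whose noncompact simple factors are as in \eqref{eq:listR}, or the sum of $\fsu(n,1)$, $n\ge2$, with a compact semisimple algebra. A smooth Poisson structure with isotropy $\fg$ at a zero is linearizable there if and only if
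\[
\rank\Pi\le\dim\fg-\rank\fg
\]
on a neighborhood of that zero. For every other semisimple algebra without Hermitian factors, this criterion fails, even for unimodular structures.
\end{theorem}

\begin{proof}
The bound holds for $\Pi_0$, so it is necessary. It implies \eqref{eq:R} in every chart, so it is sufficient by Corollary \ref{cor:lin}. The last assertion is Proposition \ref{prop:gauge}.
\end{proof}

The algebra $\fsu(1,1)\cong\fsl_2(\R)$ needs a separate argument, because Lemma \ref{lem:lie}(a) fails for it. The following lemma is a version with parameters of Zeiser's result \cite{Ze}, which rests on the isochore Morse lemma \cite{CV}.

\begin{lemma}\label{lem:sl2}
A unimodular Poisson germ with isotropy $\fc\oplus\fsl_2(\R)$, where $\fc$ is compact semisimple or zero, is linearizable.
\end{lemma}

\begin{proof}
Use an adapted chart, with variables $(y,x)\in\fc\times\R^3$. The structure is the sum of the linear structure of $\fc$ and an $L$-invariant family $P_y$ of Poisson structures on $\R^3$. Let $P^{\rm lin}$ be the linear structure of $\fsl_2(\R)$, and let $X_1,X_2,X_3$ be its Hamiltonian fields of the coordinates. Write $\ii_{P^{\rm lin}}\nu_0=\dd q$, where $\nu_0$ is a constant volume form and $q$ is a nondegenerate quadratic form.

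An invariant volume form is $L$-invariant and induces volume forms $\nu_y$ on $\R^3$ with $\dd\ii_{P_y}\nu_y=0$. We normalize them to equal $\nu_0$ at $(y,x)=0$. Radial integration gives $\ii_{P_y}\nu_y=\dd h_y$, with $h_0=q+O(|x|^3)$. By the Morse lemma with parameters, we may assume that $\dd h_y=\dd q$. Its usual proof is canonical, so it preserves the invariance in $y$. Then $P_y=P^{\rm lin}/v$, where $\nu_y=v\nu_0$ and $v(0,0)=1$.

By the main theorem of \cite{MZ1}, the third smooth Poisson cohomology of $(\R^3,P^{\rm lin})$ is $\R[[q]]\,\partial_1\wedge\partial_2\wedge\partial_3$. Together with Borel's lemma, this says that
\[
C^\infty(\R)\oplus C^\infty(\R^3)^3\to C^\infty(\R^3),\qquad(\chi,f_1,f_2,f_3)\mapsto\chi\circ q+\textstyle\sum X_if_i,
\]
is surjective. A continuous surjection of Fr\'echet spaces remains surjective on smooth families \cite[Chapters 43--44, 50]{Tr}. After cutting off and averaging over $L$, we obtain near the origin
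\[
v=\chi(y,q)+\operatorname{div}V,\qquad V=\textstyle\sum f_iX_i .
\]
Both $V$ and its divergence vanish at $x=0$, and $Vq=0$. Put $v_s=\chi+s\operatorname{div}V$. The flow of $-V/v_s$ preserves $q$, and at time one it pulls $v\nu_0$ back to $\chi\nu_0$. So we may assume that $P_y=P^{\rm lin}/\chi(y,q)$. Since $\chi(y,q)$ is a Casimir function, the coordinates $(y,\chi x)$ are linearizing.
\end{proof}

\begin{theorem}\label{thm:main}
For a real semisimple Lie algebra $\fg$, the following assertions are equivalent:
\begin{itemize}
\item[(a)] a smooth Poisson structure with isotropy $\fg$ at a zero is linearizable there if and only if its modular class vanishes on some neighborhood of that zero;
\item[(b)] $\fg=\fc\oplus\fg_0$, where $\fc$ is compact semisimple or zero, and $\fg_0$ is $0$, $\fso(2m+1,1)$ with $m\ge1$, $\fsu(n,1)$ with $n\ge1$, or $\fsl_3(\R)$.
\end{itemize}
\end{theorem}

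\begin{proof}
Linearizable germs are unimodular. Assume (b), and let $\Pi$ be unimodular. By Lemma \ref{lem:sl2}, we may suppose that $\fg$ is of type I or II. By Corollary \ref{cor:lin}, it suffices to check \eqref{eq:R} in an arbitrary adapted chart.

Consider a stratum with $\mathrm H^2(\fm,H)\ne0$. By Lemma \ref{lem:lie}(c), either $\fg_0=\fsl_3(\R)$ and $\dim(\fp\cap\fz)=2$, or $\fg_0=\fsu(n,1)$ and $\xi\notin\fk$. In both cases $\rank\fl=\ell-1$, and $\fp\cap\fz$ is maximal abelian in $\fp$. So $\fs$ is compact and lies in $\fl_\xi$, and $\fm=H\cdot\fh$ for a $\theta$-stable Cartan subalgebra $\fh$. Moreover, $\dim(\fh\cap\fl)=\ell-2$. This is clear for $\fsl_3(\R)$, and for $\fsu(n,1)$ it follows from Lemma \ref{lem:lie}(a). Proposition \ref{prop:rank} and $H$-invariance give $\rank\Pi\le2R$ on $\fm$. This proves (a).

Conversely, assume (a). By Proposition \ref{prop:deform}, $d(\fg)\le2$. If $\fg$ has a Hermitian factor, then its real rank is one, and so $\fg=\fc\oplus\fsu(n,1)$. Otherwise, Proposition \ref{prop:gauge} shows that $\fg$ is of type I, with real rank at most two. In real rank at most one, its noncompact part is $0$ or $\fso(2m+1,1)$, since $\fsl_2(\C)\cong\fso(3,1)$ and $\fsl_2(\mathbb H)\cong\fso(5,1)$. In real rank two, Proposition \ref{prop:deform} shows that $\fg$ has more than one class of Cartan subalgebras. So it has a factor $\fsl_{2m+1}(\R)$, and then $\fg=\fc\oplus\fsl_3(\R)$.
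\end{proof}

\section{The Transverse Structure of a Symplectic Leaf}\label{sec:leaf}

Theorem \ref{thm:main} applies at singular points of any rank.

\begin{corollary}
Let $q$ be a point of a Poisson manifold $(M,\Pi)$ whose isotropy algebra $\fg$ is as in Theorem \ref{thm:main}(b). The following assertions are equivalent:
\begin{itemize}
\item[(a)] $\Pi$ is unimodular near $q$;
\item[(b)] the germ of the transverse Poisson structure at $q$ is unimodular;
\item[(c)] near $q$, $\Pi$ is the product of a symplectic structure and the Lie--Poisson structure of $\fg$.
\end{itemize}
\end{corollary}

\begin{proof}
By the splitting theorem \cite{We83}, $\Pi$ is locally the product of a symplectic structure and the transverse structure. Dividing an invariant volume form by the Liouville form gives an invariant volume form on the transversal. So (a) implies (b). Theorem \ref{thm:main} shows that (b) implies (c), and (c) clearly implies (a).
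\end{proof}

For leaves with these isotropy algebras, the hypothesis of transverse unimodularity in the semilocal results of \cite[Section 8]{PVV} is therefore the same as transverse linearizability. For every other semisimple isotropy algebra, it is strictly weaker.

\end{document}
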